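\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\e}{\varepsilon}
\newcommand{\sgn}{\mathop{\rm sgn}}
\newenvironment{proof}{\noindent{\bf Proof }}{\hfill$\Box$\medskip}

\begin{document}

\title{Optimal Small-Error Quantum Algorithms for Boolean Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the quantum query complexity of formula evaluation depends
on the error probability. First, we show that every AND-OR formula of size $N$
can be evaluated with error $\e$ using $O(\sqrt{N\log(1/\e)})$ queries, and that
this is optimal for every read-once formula and every $\e\in[2^{-N},1/3]$.
More generally, we give tight bounds for all read-once formulas over the full
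binary basis. Next, we treat algorithms whose input is supplied by
bounded-error subroutines: every $T$-query algorithm can be simulated up to
error $\e$ with $O(T+\log(1/\e))$ subroutine calls. This is the main ingredient
of our upper bounds, and is a quantum counterpart of Sherstov's theorem on
robust polynomials. Finally, we deduce that $m$ instances of any Boolean
function can be computed with total error $2^{-m}$, at a cost per instance
that is within a constant factor of its bounded-error complexity.
\end{abstract}

\section{Motivation and overview of results}\label{sec:intro}

Most quantum algorithms are designed to be right with probability $2/3$.
When error $\e$ is wanted, one repeats them $O(\log(1/\e))$ times. If the
algorithm is used as a black-box, then this factor cannot be
avoided~\cite{bcwz}. For a specific function it may still be wasteful.
Buhrman, Cleve, de Wolf, and Zalka~\cite{bcwz} proved that the OR of $N$ bits
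has $\e$-error query complexity $\Theta(\sqrt{N\log(1/\e)})$, and
de Wolf~\cite{wolf} extended this to tight bounds for all symmetric functions.
Both algorithms use the fact that search can be made exact when the number of
solutions is known.

The other main generalization of OR is {\em formula evaluation}.
Following~\cite{fgg,acrsz}, Reichardt~\cite{reichardt11} showed that every
AND-OR formula of size $N$ can be evaluated with bounded error using
$O(\sqrt N)$ queries. This is optimal for read-once formulas~\cite{barnumsaks}.
Here the input is not described by a number of solutions, and the earlier
small-error methods do not apply. The best small-error algorithm that we know
of, for general formulas and even for the balanced NAND-tree, is repetition.
It takes $O(\sqrt N\log(1/\e))$ queries, so it is no better than reading the
whole input once $\e\le 2^{-\sqrt N}$. We settle the dependence on $\e$:
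every read-once formula behaves like OR.

\begin{theorem}\label{thm:main}
Let $F$ be an AND-OR formula of size $N$, and let $2^{-N}\le\e\le1/3$.
There is a quantum algorithm that evaluates $F$ with error probability
at most $\e$ using
$$
O\left(\sqrt{N\log(1/\e)}\right)
$$
queries. If $F$ is read-once, then $\Omega(\sqrt{N\log(1/\e)})$ queries are
necessary. The implied constants do not depend on $F$.
\end{theorem}

Thus $o(N)$ queries suffice whenever $\e=2^{-o(N)}$. We obtain
Theorem~\ref{thm:main} from a tight bound for read-once formulas that may also
contain XOR-gates (Theorem~\ref{thm:general}).

The algorithm cuts $F$ into $O(k)$ pieces of size $O(N/k)$, where
$k\approx\log(1/\e)$. Each piece has a bounded-error algorithm with
$O(\sqrt{N/k})$ queries. We can afford only $O(k)$ calls to these algorithms,
a constant number per piece, and yet {\em all} the answers must be right except
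with probability $2^{-k}$. For classical subroutines this is impossible:
$\Omega(k\log k)$ calls are needed already for constant error~\cite{frpu}.

This brings us to computing with {\em noisy inputs}. Quantum computers avoid
the logarithmic overhead for search~\cite{hmw}, for reading the whole
input~\cite{bnrw}, and in fact for every algorithm~\cite{bjy,bj}. These results
do not give exponentially small error at constant overhead. For polynomials,
Sherstov~\cite{sherstov:robust} proved that a bounded polynomial of degree $d$
can be made robust to noise, up to error $\e$, with degree $O(d+\log(1/\e))$.
Low degree does not in general yield a quantum algorithm. We prove the same
additive bound for algorithms (Theorem~\ref{thm:robust}).

Our simulation replaces each query by the {\em purifier} of Belovs and
Jeffery~\cite{bj}, which is a quantum walk on a line, and sends a wave packet
through the resulting chain, in the manner of~\cite{fgg}. The chain is a
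{\em transducer} in the sense of~\cite{bjy}. The original implementation of
transducers has cost polynomial in $1/\e$. Filters that improve its precision
appear in~\cite{adszz,brsl}; the general bound of~\cite{adszz} is a resolvent
norm {\em times} $\log(1/\e)$. The new step is to show that Euler summation of
the outgoing wave converges geometrically, at a rate that does not depend on
the length of the chain. The summation succeeds with a probability that we know
in advance, so one round of exact amplitude amplification~\cite{bbht} finishes
the job.

The remaining ingredients adapt known ones. Cutting formulas into pieces is a
standard technique~\cite{imz,tal}. Together
with~\cite{reichardt11,sherstov:robust} it already gives the upper bound of
Theorem~\ref{thm:main} for approximate {\em degree}. The lower bound combines a
theorem of Aaronson et al.~\cite{abkrt} with products of dual polynomials, as
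used for instance in~\cite{sherstov:sdpt}.

\section{Definitions and known results}

A query to $x\in\{0,1\}^N$ is the unitary
$\ket{j,b}\mapsto\ket{j,b\oplus x_j}$. An algorithm alternates queries with
fixed unitaries, and only the queries are counted. We write $Q_\e(f)$ for the
least number of queries needed to compute $f$ with error at most $\e$ on every
input. We write $\deg_\e(f)$ for the least degree of a real polynomial that is
within $\e$ of $f$ on $\{0,1\}^N$. Then $\deg_\e(f)\le2Q_\e(f)$~\cite{bbcmw}.

A {\em $\delta$-noisy black-box} for $x$ is a unitary
$A=\sum_j\ket j\bra j\otimes A_j$ such that, for each $j$, measuring the output
qubit of $A_j\ket0$ gives $x_j$ with probability at least $1-\delta$. The error
probabilities may depend on $j$ and are not known to the algorithm.
A {\em call} is an application of $A$ or $A^{-1}$. If each $x_j$ is computed
from some other input by a $q$-query algorithm with error $\delta$, then we have
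a $\delta$-noisy black-box for $x$ in which a call costs $q$ queries.

A {\em formula} is a rooted binary tree whose leaves are literals and whose
internal nodes are AND-, OR-, or XOR-gates. Negations elsewhere can be pushed
down to the leaves. An {\em AND-OR formula} has no XOR-gates. The {\em size} is
the number of leaves, and the formula is {\em read-once} if no variable occurs
twice. We define the {\em weight} of a formula by giving weight 1 to literals
and setting
$$
w(F\wedge G)=w(F\vee G)=\sqrt{w(F)^2+w(G)^2},\qquad w(F\oplus G)=w(F)+w(G).
$$
A formula of size $N$ has $\sqrt N\le w(F)\le N$, and $w(F)=\sqrt N$ if it is an
AND-OR formula.

For read-once $F$, the weight equals the general adversary bound, by the
composition theorem for that bound~\cite{hls,reichardt09}. The adversary bound
characterizes bounded-error complexity~\cite{reichardt11}, which gives:

\begin{fact}[Reichardt]\label{fact:upper}
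Every read-once formula $F$ has $Q_{1/3}(F)\in O(w(F))$.
\end{fact}

The {\em sensitivity graph} of $f$ joins two inputs if they differ in one bit
and have different values of $f$. Let $\Gamma_f$ be its adjacency matrix and
$\lambda(f)=\|\Gamma_f\|$.

\begin{fact}[Aaronson et al.~\cite{abkrt}]\label{fact:lower}
Every total Boolean function $f$ has $\deg_{1/3}(f)\in\Omega(\lambda(f))$.
\end{fact}

\section{Tight trade-offs for formula evaluation}

This section proves Theorem~\ref{thm:main}. The upper bound rests on the
following simulation, which is proved in Appendix~\ref{app:robust}.

\begin{theorem}\label{thm:robust}
Let $T\ge1$ and $0<\e,\delta\le1/3$. For every $T$-query algorithm there is an
algorithm that, given any $\delta$-noisy black-box for $x$, makes
$$
O\left(T+\frac{\log(1/\e)}{\log(1/\delta)}\right)
$$
calls and ends within Euclidean distance $\e$ of $\ket{\psi_x}\ket\chi$.
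Here $\ket{\psi_x}$ is the final state of the original algorithm on input $x$,
and $\ket\chi$ is a fixed state.
\end{theorem}

We also need a way to cut up a formula that serves both the upper and the lower
bound. The {\em neutral} value of a gate is 1 for AND, and 0 for OR and XOR.
A read-once formula is not constant. Hence we can {\em prune} any proper
subformula of a read-once formula: fix its variables so that it takes the
neutral value of its parent, and remove that parent. What is left is a
read-once formula on all the other variables.

An {\em $m$-splitting} of a read-once formula $F$ is a list $F_1,\ldots,F_m$ of
read-once formulas on disjoint sets of variables such that, after fixing the
other variables, $F$ computes $G(F_1,\ldots,F_m)$ for some read-once formula $G$
of size $m$. Define
$$
w_k(F)=\max\Big\{\sum_{i=1}^m w(F_i)\ :\ m\le k,\
F_1,\ldots,F_m\mbox{ is an $m$-splitting of }F\Big\}.
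$$
If $F$ has size $N$, then pruning all but $\min(k,N)$ leaves shows that
\begin{equation}\label{eq:trivial}
w_k(F)\ge\min(k,N).
\end{equation}
The next lemma is proved in Appendix~\ref{app:cut}.

\begin{lemma}\label{lem:cut}
For every read-once formula $F$ and real $\tau\ge1$ there is an integer
$M=M(\tau)\ge0$ such that:
\begin{enumerate}
\item[(a)] The value of $F$ is determined by the values of at most $8M+4$
read-once formulas, each of weight at most $2\tau$.
\item[(b)] For every $m$ with $1\le m\le\lceil M/2\rceil$, there is an
$m$-splitting of $F$ in which every formula has weight at least $\tau/3$.
\end{enumerate}
\end{lemma}

Splittings give lower bounds through the following two lemmas.

\begin{lemma}\label{lem:lambda}
Every read-once formula $F$ has $\deg_{1/3}(F)\in\Omega(w(F))$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:lower} it suffices to prove $\lambda(F)\ge w(F)$, which we do
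by induction. A literal has $\lambda=1$. If $F=G\oplus H$, then
$\Gamma_F=\Gamma_G\otimes I+I\otimes\Gamma_H$, so
$\lambda(F)=\lambda(G)+\lambda(H)$. Suppose $F=G\wedge H$. The sensitivity graph
is bipartite, so there are unit vectors $g_b$ supported on $G^{-1}(b)$ with
$g_0^T\Gamma_Gg_1=\lambda(G)$, and similarly $h_0,h_1$ for $H$. Put
$\ell=\sqrt{\lambda(G)^2+\lambda(H)^2}$. The unit vectors
$$
u_1=g_1\otimes h_1,\qquad
u_0=\big(\lambda(G)\,g_0\otimes h_1+\lambda(H)\,g_1\otimes h_0\big)/\ell
$$
satisfy $u_0^T\Gamma_Fu_1=\ell$. For OR, exchange the roles of 0 and 1.
\end{proof}

\begin{lemma}\label{lem:product}
Let $G:\{0,1\}^m\to\{0,1\}$ have degree exactly $m$ as a multilinear polynomial,
and let $f_1,\ldots,f_m$ be non-constant Boolean functions on disjoint sets of
variables. If $\e\le3^{-m}$, then
$$
\deg_\e\big(G(f_1,\ldots,f_m)\big)\ge\sum_{i=1}^m\deg_{1/3}(f_i).
$$
\end{lemma}

\begin{proof}
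Let $d_i=\deg_{1/3}(f_i)\ge1$. By linear programming duality there is a real
function $\phi_i$ with $\|\phi_i\|_1=1$ and $\langle\phi_i,f_i\rangle>1/3$ that
is orthogonal to all polynomials of degree less than $d_i$. The product
$\phi=\phi_1\otimes\cdots\otimes\phi_m$ has $\|\phi\|_1=1$, and it is orthogonal
to every monomial of degree less than $\sum_id_i$.

Expand $G$ as a multilinear polynomial. Its coefficients are integers, and the
top coefficient $c$ is nonzero. Each $\phi_i$ is orthogonal to constants, so
only the top monomial contributes to the inner product with $\phi$:
$$
|\langle\phi,G(f_1,\ldots,f_m)\rangle|
=|c|\prod_i\langle\phi_i,f_i\rangle>3^{-m}.
$$
Hence every polynomial of degree less than $\sum_id_i$ has error greater than
$3^{-m}$ on some input.
\end{proof}

We can now characterize the complexity of every read-once formula at every
error probability.

\begin{theorem}\label{thm:general}
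Let $F$ be a read-once formula with AND-, OR-, and XOR-gates, let $0<\e\le1/3$,
and put $k=\lfloor\log_3(1/\e)\rfloor$. Then both $Q_\e(F)$ and $\deg_\e(F)$ are
$\Theta(w_k(F))$, with universal constants.
\end{theorem}

\begin{proof}
If $p$ and $q$ represent the inputs of a gate, then $pq$, $p+q-pq$, or $p+q-2pq$
represents its output. So a read-once formula of size $m$ has degree $m$.
Fixing variables does not increase $\deg_\e$. Applying Lemmas~\ref{lem:lambda}
and~\ref{lem:product} to an optimal splitting gives
$2Q_\e(F)\ge\deg_\e(F)\in\Omega(w_k(F))$.

It remains to show $Q_\e(F)\in O(w_k(F))$. Let $N$ be the size of $F$, and let
$\tau$ be the least of $1,2,4,\ldots$ with $M(\tau)<2k$. It exists, because
Lemma~\ref{lem:cut}(b) forces $M(\tau)=0$ for $\tau>3N$. By
Lemma~\ref{lem:cut}(a), $F$ is determined by $n\le16k$ formulas of weight at
most $2\tau$. There are two cases.

{\bf Case 1: $\tau=1$.}
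Each of the $n$ formulas has size at most 4. Since $F$ depends on all its
variables, $N\le64k$. We query the whole input, and $N\in O(w_k(F))$
by~(\ref{eq:trivial}).

{\bf Case 2: $\tau\ge2$.}
Let $y\in\{0,1\}^n$ list the values of the $n$ formulas. By
Fact~\ref{fact:upper} we have a $1/3$-noisy black-box for $y$ in which a call
costs $O(\tau)$ queries. Apply Theorem~\ref{thm:robust} to the $n$-query
algorithm that reads all of $y$. This finds $y$, and hence the value of $F$,
with error at most $\e$. It makes $O(n+\log(1/\e))=O(k)$ calls, so $O(k\tau)$
queries. On the other hand $M(\tau/2)\ge2k$, so Lemma~\ref{lem:cut}(b) gives
$w_k(F)\ge k\tau/6$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:main} }
For the upper bound we may treat the leaves as distinct variables, so assume
that $F$ is read-once. We have $1\le k\le N$, and by Theorem~\ref{thm:general}
it suffices to show $w_k(F)\in\Theta(\sqrt{Nk})$.

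Consider a splitting $F_1,\ldots,F_m$. By pruning, each $F_i$ is, up to
negation, a restriction of $F$. Every restriction of $F$ is monotone or
anti-monotone in each variable. A read-once formula with an XOR-gate does not
have this property, because it can be pruned to the XOR of two literals. So the
$F_i$ are AND-OR formulas, and $\sum_iw(F_i)^2\le N$. Cauchy--Schwarz gives
$w_k(F)\le\sqrt{Nk}$.

If $N<100k$, then the lower bound follows from~(\ref{eq:trivial}). Otherwise
apply Lemma~\ref{lem:cut} with $\tau=\sqrt{N/(100k)}$. The formulas in part~(a)
have size at most $4\tau^2$ and together contain all $N$ variables. Hence
$8M+4\ge25k$, so $M\ge2k$. Part~(b) now gives
$w_k(F)\ge k\tau/3=\sqrt{Nk}/30$.
\hfill$\Box$\medskip

With XOR-gates, reducing the error can be cheaper still. The XOR of $a$ ORs of
$b$ variables each has weight $a\sqrt b$, so it needs $\Omega(a\sqrt b)$ queries
for error $1/3$. By Theorem~\ref{thm:robust}, $O(a\sqrt b)$ queries already
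achieve error $2^{-a}$.

\section{Applications of Theorem~\ref{thm:robust} to composition}

Let $f\circ g$ denote $f$ applied to the values of $g$ on disjoint inputs. Here
$g$ is Boolean, while $f$ may have any range, and both may be partial. Suppose
the algorithm for $f$ makes $T$ queries and we aim for error $O(\e)$. The usual
analysis asks for a subroutine for $g$ whose error is much {\em smaller} than
$\e$. It turns out that error $\e^{1/T}$ is enough.

\begin{theorem}\label{thm:compose}
Let $0<\e\le1/6$, $T=Q_\e(f)\ge1$, and $\delta=\min(1/3,\e^{1/T})$. Then
$$
Q_{2\e}(f\circ g)\in O\big(Q_\e(f)\,Q_\delta(g)\big).
$$
Also, for all $m\ge1$ and $0<\delta\le1/3$, one can compute $m$ instances of $g$
with $O(m\,Q_\delta(g))$ queries, in such a way that all $m$ answers are correct
with probability at least $1-\delta^m$.
\end{theorem}

\begin{proof}
The algorithm for $g$ gives a $\delta$-noisy black-box for the input of $f$, and
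$\log(1/\e)/\log(1/\delta)\le T$. So Theorem~\ref{thm:robust} uses $O(T)$ calls.
Moving the final state by $\e$ changes the error probability by at most $\e$.
For the second claim, simulate the algorithm that reads all $m$ bits, with
$\e=\delta^m$.
\end{proof}

Neither term in Theorem~\ref{thm:robust} can be improved. The first is needed
because an ordinary query gate is itself a $\delta$-noisy black-box. The second
is needed even for $T=1$. We show this from the growth of Chebyshev
polynomials, which is how~\cite{bcwz} bounds the error of search.

\begin{theorem}\label{thm:optimal}
Let $0<\e,\delta\le1/3$. An algorithm that determines one bit with error at most
$\e$ from every $\delta$-noisy black-box makes
$\Omega(\log(1/\e)/\log(1/\delta))$ calls.
\end{theorem}

\begin{proof}
Let the black-box rotate one qubit over an angle $\theta$, so that it outputs 1
with probability $\sin^2\theta$. After $t$ calls, the acceptance probability is
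a trigonometric polynomial in $\theta$ of degree at most $2t$. Its average over
$\theta$ and $-\theta$ equals $r(\cos\theta)$ for a polynomial $r$ of degree at
most $2t$. We have $0\le r\le\e$ on $[\sqrt{1-\delta},1]$, and $r(0)\ge2/3$.
Mapping this interval affinely onto $[-1,1]$ sends 0 to a point of absolute
value at most $4/\delta$. A polynomial of degree $d$ that is bounded by 1 on
$[-1,1]$ has absolute value at most $(2|z|)^d$ at real $z$ with $|z|\ge1$, by
the extremal property of Chebyshev polynomials~\cite{rivlin}. Hence
$2/3\le\e(8/\delta)^{2t}$.
\end{proof}

Finally, the method also gives tight bounds for other gates. Let $F_h$ be the
recursive majority-of-three function of height $h$, on $N=3^h$ variables. It has
degree $N$, and $Q_{1/3}(F_h)\in O(2^h)$~\cite{rs}. Also $\lambda(F_h)=2^h$,
because $\lambda$ is multiplicative under composition~\cite{abkrt}. For
$2^{-N}\le\e\le1/3$, take the largest $j$ with $3^j\le\log_3(1/\e)$ and write
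$F_h=F_j\circ F_{h-j}$. Theorem~\ref{thm:robust}, Fact~\ref{fact:lower}, and
Lemma~\ref{lem:product} give
$$
Q_\e(F_h)\in\Theta(3^j2^{h-j})
=\Theta\big(N^{c}(\log(1/\e))^{1-c}\big),\qquad c=\log_32.
$$

\begin{thebibliography}{99}\small\setlength{\itemsep}{0pt}

\bibitem{abkrt}
S.~Aaronson, S.~Ben-David, R.~Kothari, S.~Rao, and A.~Tal.
Degree vs.\ approximate degree and quantum implications of Huang's sensitivity
theorem. In {\em Proceedings of 53rd STOC}, 2021. arXiv:2010.12629.

\bibitem{acrsz}
A.~Ambainis, A.~Childs, B.~Reichardt, R.~\v{S}palek, and S.~Zhang.
Any AND-OR formula of size $N$ can be evaluated in time $N^{1/2+o(1)}$ on a
quantum computer. {\em SIAM Journal on Computing}, 39(6), 2010.

\bibitem{adszz}
D.~An, D.~Dong, C.~Shao, Y.~Zhang, and C.~Zhao.
Transducer-based linear combination of unitaries: theory and applications.
arXiv:2609.40073, 2026.

\bibitem{barnumsaks}
H.~Barnum and M.~Saks.
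A lower bound on the quantum query complexity of read-once functions.
{\em Journal of Computer and System Sciences}, 69(2), 2004.

\bibitem{bbcmw}
R.~Beals, H.~Buhrman, R.~Cleve, M.~Mosca, and R.~de Wolf.
Quantum lower bounds by polynomials. {\em Journal of the ACM}, 48(4), 2001.

\bibitem{bj}
A.~Belovs and S.~Jeffery.
Space-efficient quantum error reduction without log factors.
arXiv:2502.09249, 2025.

\bibitem{bjy}
A.~Belovs, S.~Jeffery, and D.~Yolcu.
Taming quantum time complexity. {\em Quantum}, 8, 2024.

\bibitem{brsl}
D.~W. Berry, A.~Rawat, S.~Simon, and G.~H. Low.
Root-sparsity scaling for Hamiltonian simulation, differential equations and
linear-system solvers. arXiv:2610.02939, 2026.

\bibitem{bbht}
M.~Boyer, G.~Brassard, P.~H{\o}yer, and A.~Tapp.
Tight bounds on quantum searching.
{\em Fortschritte der Physik}, 46(4--5), 1998.

\bibitem{bcwz}
H.~Buhrman, R.~Cleve, R.~de Wolf, and C.~Zalka.
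Bounds for small-error and zero-error quantum algorithms.
In {\em Proceedings of 40th FOCS}, 1999.

\bibitem{bnrw}
H.~Buhrman, I.~Newman, H.~R\"ohrig, and R.~de Wolf.
Robust polynomials and quantum algorithms.
{\em Theory of Computing Systems}, 40(4), 2007.

\bibitem{fgg}
E.~Farhi, J.~Goldstone, and S.~Gutmann.
A quantum algorithm for the Hamiltonian NAND tree.
{\em Theory of Computing}, 4, 2008.

\bibitem{frpu}
U.~Feige, P.~Raghavan, D.~Peleg, and E.~Upfal.
Computing with noisy information. {\em SIAM Journal on Computing}, 23(5), 1994.

\bibitem{hls}
P.~H{\o}yer, T.~Lee, and R.~\v{S}palek.
Negative weights make adversaries stronger.
In {\em Proceedings of 39th STOC}, 2007.

\bibitem{hmw}
P.~H{\o}yer, M.~Mosca, and R.~de Wolf.
Quantum search on bounded-error inputs.
In {\em Proceedings of 30th ICALP}, 2003.

\bibitem{imz}
R.~Impagliazzo, R.~Meka, and D.~Zuckerman.
Pseudorandomness from shrinkage. In {\em Proceedings of 53rd FOCS}, 2012.

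\bibitem{reichardt09}
B.~Reichardt.
Span programs and quantum query complexity: The general adversary bound is
nearly tight for every Boolean function.
In {\em Proceedings of 50th FOCS}, 2009. Full version arXiv:0904.2759.

\bibitem{reichardt11}
B.~Reichardt.
Reflections for quantum query algorithms.
In {\em Proceedings of 22nd SODA}, 2011.

\bibitem{rs}
B.~Reichardt and R.~\v{S}palek.
Span-program-based quantum algorithm for evaluating formulas.
{\em Theory of Computing}, 8, 2012.

\bibitem{rivlin}
T.~J. Rivlin. {\em Chebyshev Polynomials}. Wiley, second edition, 1990.

\bibitem{sherstov:sdpt}
A.~Sherstov.
Strong direct product theorems for quantum communication and query complexity.
{\em SIAM Journal on Computing}, 41(5), 2012.

\bibitem{sherstov:robust}
A.~Sherstov.
Making polynomials robust to noise. {\em Theory of Computing}, 9, 2013.

\bibitem{tal}
A.~Tal.
Shrinkage of De Morgan formulae by spectral techniques.
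In {\em Proceedings of 55th FOCS}, 2014.

\bibitem{wolf}
R.~de Wolf.
A note on quantum algorithms and the minimal degree of $\epsilon$-error
polynomials for symmetric functions.
{\em Quantum Information and Computation}, 8(10), 2008.

\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:robust}}\label{app:robust}

We prove a more general statement, about any reflection that is available only
approximately. Let $R$ be a Hermitian unitary on ${\cal A}\otimes{\cal B}$, where
${\cal A}$ is the space of the algorithm and ${\cal B}$ is workspace. Let
$H=(I\otimes\bra0)R(I\otimes\ket0)$, which is a Hermitian contraction on
${\cal A}$.

\begin{theorem}\label{thm:reflect}
Let $0<\sigma\le1/16$, and suppose that every eigenvalue $h$ of $H$ has
$1-h^2\le\sigma^2$. Let $U_0,\ldots,U_T$ be unitaries on ${\cal A}$, and
$$
\ket\psi=U_T\sgn(H)\,U_{T-1}\cdots U_1\sgn(H)\,U_0\ket0 .
$$
For every integer $n\ge1$ there is a network with $3(T+4n)$ controlled-$R$ gates
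whose final state is within distance $4e^{2\sigma T}(4\sigma)^n$ of
$\ket\psi\ket\chi$. The state $\ket\chi$ and the other gates do not depend
on $R$.
\end{theorem}

Let us first deduce Theorem~\ref{thm:robust}. By taking the majority of a
constant number of runs, we may assume $\delta\le2^{-10}$. Up to Hadamard gates
on $b$, a query is the map $\ket{j,b}\mapsto(-1)^{bx_j}\ket{j,b}$. Let
$R=A^{-1}ZA$, where $Z$ flips the sign if both $b$ and the output qubit are 1.
A controlled-$R$ costs two calls, since only $Z$ has to be controlled. If
$A_j\ket0$ outputs 1 with probability $p_j$, then $H$ is diagonal with entries
$1-2bp_j$. So $\sgn(H)$ is the query, and $1-h^2\le4p_j(1-p_j)\le4\delta$.
Taking
$$
\sigma=2\sqrt\delta,\qquad
n=\left\lceil\frac{2\sigma T+\ln(4/\e)}{\ln(1/(4\sigma))}\right\rceil
$$
gives distance at most $\e$, with
$6(T+4n)\in O(T+\log(1/\e)/\log(1/\delta))$ calls.

The proof of Theorem~\ref{thm:reflect} has three parts. We build a walk that
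releases its output in portions, after different delays. We show that a suitable
sum of the first few portions is very close to $\ket\psi$. Then we form this sum
by interference.

\paragraph{The walk.}
Add two counters, a {\em stage} $q\in\mathbb Z$ and a {\em depth}
$d\in\{0,1,\ldots\}$. Let $P=I\otimes\ket0\bra0$ on ${\cal A}\otimes{\cal B}$.
At even depth we call the range of $P$ the {\em upper port} and the range of
$I-P$ the {\em lower port}. At odd depth the names are exchanged. Thus the lower
port at depth $d$ and the upper port at depth $d+1$ are the same subspace of
${\cal A}\otimes{\cal B}$. One step of the walk consists of two unitaries:
\begin{enumerate}
\item {\em Scatter.} If $1\le q\le T$, apply $(-1)^dR$.
\item {\em Move.} For every $d\ge0$, exchange the lower port at depth $d$ with
the upper port at depth $d+1$, by changing the depth counter. In the upper port
at depth 0, apply $U_q$ if $1\le q\le T$, and then increase $q$ by 1 in any case.
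\end{enumerate}
A step uses one controlled-$R$. Each of the stages $1,\ldots,T$ is a version of
the purifier of~\cite{bj}. At the other stages, a state in the upper port at
depth 0 just advances by one stage per step. We will run the walk for a bounded
number of steps. The counters can therefore be made finite, by taking $q$ modulo
a large number and by fixing the lower port at a depth that is never reached.

For an eigenvalue $h$ of $H$, put $s=\sqrt{1-h^2}\le\sigma$ and define
\begin{equation}\label{eq:theta}
\Theta_h(z)=\frac{2h}{(1-z)+(1+z)\sqrt{1-u}},\qquad u=\frac{4s^2z}{(1+z)^2},
\end{equation}
with the principal square root.

\begin{lemma}\label{lem:theta}
The function $\Theta_h$ is analytic on a neighborhood of
$\{z\in\mathbb C:|1+z|\ge4\sigma\}$, and on this set
$|\Theta_h(z)|\le1/(1-\sigma)$. Moreover $\Theta_h(1)=\sgn(h)$. The Taylor series
of $\Theta_h$ at 0 is the unique formal power series with
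\begin{equation}\label{eq:fix}
\Theta=h+z\Theta-hz\Theta^2 .
\end{equation}
\end{lemma}

\begin{proof}
On the given set we have $|z|/|1+z|\le1+1/(4\sigma)\le1/(2\sigma)$. Hence
$|1+z|\,|u|\le2\sigma$ and $|u|\le1/2$, so the square root is analytic. Also
$|\sqrt{1-u}-1|\le|u|$. The denominator in~(\ref{eq:theta}) equals
$2+(1+z)(\sqrt{1-u}-1)$, so it has absolute value at least $2-2\sigma$. This
proves the first claim. At $z=1$ we have $u=s^2$, and the denominator is $2|h|$.
Finally, $(1+z)^2(1-u)=(1-z)^2+4h^2z$, so (\ref{eq:theta}) is a root of the
quadratic equation~(\ref{eq:fix}). That equation determines each coefficient of
a power series from the earlier ones.
\end{proof}

Let $\Theta_H(z)$ be the operator that acts as $\Theta_h(z)$ on the
$h$-eigenspace of $H$. Define a vector-valued function and its Taylor
coefficients at 0 by
$$
g(z)=U_T\Theta_H(z)\,U_{T-1}\cdots U_1\Theta_H(z)\,U_0\ket0
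=\sum_{j\ge0}g_jz^j .
$$
By Lemma~\ref{lem:theta}, $g(1)=\ket\psi$, and
$\|g(z)\|\le(1-\sigma)^{-T}\le e^{2\sigma T}$ whenever $|1+z|\ge4\sigma$.

\begin{lemma}\label{lem:delay}
Start the walk with $U_0\ket0\otimes\ket0$ at stage 1 and depth 0. The vector
that enters stage $T+1$ at the end of step $T+2j$ is $g_j\otimes\ket0$. Nothing
enters it at other times.
\end{lemma}

\begin{proof}
Consider one stage $q\in\{1,\ldots,T\}$. Let $e$ be a unit eigenvector of $H$
with eigenvalue $h$, and put $e_0=e\otimes\ket0$. We claim that if $e_0$ enters
the stage, then the amplitude with which it leaves $2j+1$ steps later (before
$U_q$ is applied) is the coefficient of $z^j$ in $\Theta_h$, and that nothing
else leaves. If $s=0$ this is clear, since $Re_0=he_0$ and $\Theta_h=h$.

Otherwise $Re_0=he_0+se_1$ for a unit vector $e_1$ in the range of $I-P$, and
$R^2=I$ gives $Re_1=se_0-he_1$. Inside the stage, the state of
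${\cal A}\otimes{\cal B}$ stays in the span of $e_0$ and $e_1$. In the basis
(upper, lower), scattering at depth $d$ has the matrix
$$
\begin{pmatrix}h&(-1)^ds\\(-1)^ds&-h\end{pmatrix}.
$$
Place amplitude 1 in the upper port at depth $d$, and remove whatever later
leaves that port upwards. Let $\theta_d(\zeta)$ be the power series whose
coefficient of $\zeta^t$ is the amplitude that leaves in step $t+1$. Amplitude
$h$ leaves at once. Every other path turns downwards, makes one or more
excursions below depth $d$, and turns upwards. The two turns contribute $s^2$.
Each excursion contributes $\zeta^2\theta_{d+1}$, and each reflection between
two excursions contributes $-h$. Hence
$$
\theta_d=h+\frac{s^2\zeta^2\theta_{d+1}}{1+h\zeta^2\theta_{d+1}}
=\frac{h+\zeta^2\theta_{d+1}}{1+h\zeta^2\theta_{d+1}} .
$$
By induction on $t$, the coefficient of $\zeta^t$ does not depend on $d$, and it
vanishes for odd $t$. So $\theta_0$, as a series in $z=\zeta^2$,
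satisfies~(\ref{eq:fix}). This proves the claim.

By linearity, stage $q$ multiplies the generating function of the incoming
vectors by $\zeta U_q\Theta_H(\zeta^2)$. Nothing ever returns to an earlier
stage, so the $T$ stages together give $\zeta^Tg(\zeta^2)$.
\end{proof}

\paragraph{Summing the portions.}
The function $g$ may have singularities on the unit circle, so we cannot expect
the partial sums $S_r=g_0+\cdots+g_r$ to converge quickly. However, all the
singularities lie close to $-1$, and Euler summation suppresses them. Let $X$ be
the number of heads in $n$ fair coin flips, and put
$\eta=e^{2\sigma T}(4\sigma)^n$.

\begin{lemma}\label{lem:euler}
For every integer $J\in[0,n]$ we have
$\big\|\mathbb E[S_{J+X}]-\ket\psi\big\|\le\eta$.
\end{lemma}

\begin{proof}
The vector $S_r$ is the residue at 0 of $g(z)/((1-z)z^{r+1})$, and
$\mathbb E[z^{-X}]=((1+z)/(2z))^n$. So $\mathbb E[S_{J+X}]$ is the residue at
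0 of
$$
\Phi(z)=\frac{g(z)}{(1-z)\,z^{n+J+1}}\left(\frac{1+z}2\right)^n .
$$
Let $C$ be the circle $|1+z|=4\sigma$. Outside $C$, the only other pole of
$\Phi$ is at $z=1$, with residue $-g(1)=-\ket\psi$. Since $g$ is bounded there,
$\|\Phi(z)\|\in O(|z|^{-2})$ as $z\to\infty$. The residue theorem gives
$$
\mathbb E[S_{J+X}]-\ket\psi=-\frac1{2\pi i}\oint_C\Phi(z)\,dz .
$$
The radius of $C$ is at most $1/4$, so on $C$ we have $|z|\ge3/4$ and
$|1-z|\ge1$. The right-hand side therefore has norm at most
$\frac14\,e^{2\sigma T}(4/3)^{2n+1}(2\sigma)^n\le\eta$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:reflect} }
We may assume $\eta\le1$, since otherwise the claim is trivial. Let $B$ be the
network that prepares $U_0\ket0\otimes\ket0$ at depth 0, puts the stage counter
in the state $n^{-1/2}\sum_{l=0}^{n-1}\ket{1-2l}$, and performs $K=T+4n$ steps
of the walk. Let $\ket\gamma$ be its final state.

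The $l$th term of the initial state reaches stage 1 after $2l$ steps. For
$0\le m\le2n$, put $q_m=K+1-2m\ge T+1$. By Lemma~\ref{lem:delay}, the part of
$\ket\gamma$ at stage $q_m$ is
$$
v_m=\frac1{\sqrt n}\sum_{l=0}^{n-1}g_{m-l},
$$
where $g_j=0$ for $j<0$. In this part the depth and the register ${\cal B}$ are
both 0, and we omit them from the notation.

Let $b_m=\Pr[n+X\ge m]$. This vanishes for $m>2n$, and
$\sum_{m\ge0}b_m^2\le2n+1\le4n$. Hence there is a $c\ge0$ such that
$$
\ket\beta=\frac1{2\sqrt n}\sum_{m=0}^{2n}b_m\ket{q_m}+c\,\ket{K+2}
$$
is a unit vector. Let $\Pi$ project the stage counter onto $\ket\beta$. The walk
does not reach stage $K+2$, and
$$
\frac1{2\sqrt n}\sum_{m=0}^{2n}b_mv_m
=\frac1{2n}\sum_{l=0}^{n-1}\sum_{j\ge0}\Pr[j\le n-l+X]\,g_j
=\frac1{2n}\sum_{l=0}^{n-1}\mathbb E[S_{n-l+X}] .
$$
By Lemma~\ref{lem:euler},
$$
\Pi\ket\gamma=\tfrac12\big(\ket\psi+v\big)\ket\beta
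\quad\mbox{for some $v$ with }\|v\|\le\eta .
$$

Thus the success probability $p=\|\Pi\ket\gamma\|^2$ is almost exactly $1/4$,
whatever $R$ is: $|1-4p|\le2\eta+\eta^2\le3\eta$. One round of amplitude
amplification produces
$$
\big(2\ket\gamma\bra\gamma-I\big)(I-2\Pi)\ket\gamma
=(1-4p)\ket\gamma+2\Pi\ket\gamma ,
$$
which is within $3\eta+\eta$ of $\ket\psi\ket\beta$. The reflection about
$\ket\gamma$ uses $B$ and $B^{-1}$ once each, and $R^{-1}=R$. The whole network
therefore contains $3K$ controlled-$R$ gates.
\hfill$\Box$

\section{Proof of Lemma~\ref{lem:cut}}\label{app:cut}

Working upwards from the leaves, we give each node $v$ a {\em residual weight}
$r(v)$, and we {\em mark} $v$ if $r(v)\ge\tau$. A leaf has residual weight 1.
A gate combines the residual weights of its children by the same rule as $w$,
except that a marked child counts as 0. An unmarked child counts for less than
$\tau$, so $r(v)\le2\tau$ for all $v$. Let $M$ be the number of marked nodes.

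\medskip\noindent{\bf Part (a).}
Call a node a {\em cut node} if it is marked, if it is the root, or if the
subtrees of both its children contain a marked node. There are at most $2M+1$
cut nodes. The lowest common ancestor of two incomparable cut nodes is again a
cut node. Hence the subtree of each child of a cut node $v$ contains at most one
topmost cut node. We call these at most two nodes the {\em holes} of $v$.

Replace the holes of $v$ by constants and simplify the subformula at $v$. The
result is a constant or a read-once formula. Every marked node strictly below
$v$ is a hole or lies below one. Both rules for combining weights are monotone,
and negating a formula does not change its weight. By induction from the leaves,
the resulting formula therefore has weight at most $r(v)\le2\tau$.

There are at most four choices of the constants for each $v$, so we obtain at
most $8M+4$ formulas. Their values determine the values of all cut nodes, from
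the bottom up, and hence the value of $F$.

\medskip\noindent{\bf Part (b).}
Assume $M\ge1$. The marked nodes form a forest under the ancestor relation. Call
a marked node {\em simple} if it has at most one child in this forest. A forest
has more leaves than nodes with two or more children, so at least
$\lceil M/2\rceil$ marked nodes are simple. We assign a formula $F_v$ of weight
at least $\tau/3$ to each simple node $v$.

If $v$ has no marked node below it, let $F_v$ be the subformula at $v$. Its
weight is $r(v)\ge\tau$.

Otherwise, let $u$ be the child of $v$ in the forest. Each gate on the path from
the parent of $u$ up to $v$ has one input off the path, which we call its
{\em side formula}. The side formulas contain no marked nodes. Let $a_\wedge$ be
the weight of the AND of the side formulas of the AND-gates on the path, or 0 if
there are none. Define $a_\vee$ and $a_\oplus$ in the same way. Induction along
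the path, using $\sqrt{(a+b)^2+c^2}\le\sqrt{a^2+c^2}+b$ for $a,b,c\ge0$, gives
$$
\tau\le r(v)\le a_\wedge+a_\vee+a_\oplus .
$$
Choose a type of gate $\circ$ with $a_\circ\ge\tau/3$. Let $F_v$ combine the
side formulas of that type by $\circ$, and prune the other side formulas. Since
$\circ$ is associative and commutative, the subformula at $v$ can now be
rewritten as the subformula at $u$, joined to $F_v$ by one $\circ$-gate.

Different simple nodes involve disjoint sets of gates and variables, so these
changes can all be made together. We obtain a read-once formula for a
restriction of $F$ that has the $F_v$ as disjoint subformulas. Keep any $m$ of
them, and prune all other leaves one at a time. What remains is a read-once
formula of size $m$ applied to the chosen $F_v$, so these form the required
$m$-splitting.
\hfill$\Box$

\end{document}
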